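\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[thm]{Remark}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Universality of the Dirac Spectrum\\ for Unitary Lattice Gauge Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The local eigenvalue statistics of the staggered Dirac operator are found for $U(n)$ gauge theory on a fixed lattice as $n\to\infty$, for every polynomial action and every coupling. At each nonzero point where the limiting density is positive, they are given by the sine kernel. If the density is positive at the origin, which is proved at strong coupling, the statistics there are given by the Bessel kernel on the Banks--Casher scale. The same holds for hopping operators on regular graphs of degree at least three. The proof rests on the Schwinger--Dyson equation for a product of resolvents taken at two different scales. It needs neither determinant formulas nor a solution of the model in the global regime.\medskip

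\emph{Key words}: unitary matrix models, lattice gauge theory, Dirac operator, local eigenvalue statistics, universality.\smallskip

\emph{Mathematics Subject Classification 2020}: 60B20, 81T25, 15B52.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finite connected graph with vertex set $X$, in which every vertex has degree $d$. Multiple edges and loops are allowed, and a loop counts twice. An oriented edge $e$ runs from $e_-$ to $e_+$, and $\bar e$ is its reverse. A gauge field is a family of matrices $U_e\in U(n)$ with $U_{\bar e}=U_e^*$. On $\mathbb C^X\otimes\mathbb C^n$ let $P_x$ be the projection onto the component at $x$, and put $(u_e\psi)_x=\delta_{x,e_-}U_e\psi_{e_+}$. For a path $\gamma=(e_1,\dots,e_k)$ put $u_\gamma=u_{e_1}\cdots u_{e_k}$; the empty path at $x$ gives $P_x$. The operators $u_\gamma$ span a $*$-algebra $\cP$. Given any $V=V^*\in\cP$, we consider the probability law
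\begin{equation}\label{model}
Z_n^{-1}\exp\{-n\Tr V(U)\}\prod dU_e ,
\end{equation}
with one Haar measure for each unoriented edge, and the Hermitian matrix
\begin{equation}\label{H}
H=\sum_e c_eu_e,\qquad c_{\bar e}=\overline{c_e}\neq0 .
\end{equation}

The main example is a periodic lattice of dimension $D\ge2$ with even sides. If $V=-\frac\beta2\sum_p(u_p+u_p^*)$, where $p$ runs over the plaquettes, then \eqref{model} is Wilson's gauge theory \cite{Wi} in the 't~Hooft scaling. If $c_e=\frac i2(-1)^{x_1+\dots+x_{\mu-1}}$ on the edge leaving $x$ in the positive direction $\mu$, then $H$ is $i$ times the staggered Dirac operator \cite{Su}. Constant $c_e$ give the covariant Laplacian, up to a shift.

The global regime concerns the measure $N_n=n^{-1}\sum_j\delta_{\lambda_j}$, of mass $|X|$, where the $\lambda_j$ are the eigenvalues of $H$. For small $V$ it converges to a nonrandom limit \cite{CGM}. For general $V$ we make no such assumption, and $N$ denotes any limit in distribution of a subsequence of $N_n$. It may be random.

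The local regime concerns the point process
\[
\xi_n=\sum_j\delta_{n(\lambda_j-\lambda_0)} .
\]
The universality conjecture says that its limit, up to a dilation, does not depend on $V$. For $\lambda_0\ne0$ it should be determinantal with the kernel
\begin{equation}\label{sine}
\frac{\sin\pi(x-y)}{\pi(x-y)} .
\end{equation}
If $\Gamma$ is bipartite, the spectrum is symmetric. The positive points near $\lambda_0=0$ should then be governed by the kernel of the chiral unitary ensemble,
\begin{equation}\label{bessel}
\sqrt{xy}\;\frac{xJ_1(x)J_0(y)-yJ_0(x)J_1(y)}{x^2-y^2},\qquad x,y>0 .
\end{equation}

When $\Gamma$ is a single loop, \eqref{model} is the unitary matrix model, or one-plaquette model \cite{GW}. There \eqref{sine} was obtained by Dyson \cite{Dy} for $V=0$. Poplavskyi \cite{Po} proved it for $C^2$ potentials that are locally $C^3$, by the method of Pastur and Shcherbina \cite{PS}. For Bessel kernels in one-matrix models see \cite{KV}. These proofs use determinant formulas, which are not available on a lattice.

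For the Dirac operator, the conjecture at the origin is due to Shuryak, Verbaarschot and Zahed \cite{SV,VZ}, and the one in the bulk to Halasz and Verbaarschot \cite{HV}. The limit of large $n$ at fixed volume was studied by Narayanan and Neuberger \cite{NN}. The evidence comes from simulations and effective field theory (see \cite{VW}). In the literature on several matrices, universality is proved for weak interactions and polynomials close to one of the matrices \cite{FG}. It is also proved for independent matrices, namely for sums \cite{CL} and for noncomposite polynomials in Wigner matrices \cite{PW}. These results do not cover \eqref{model}--\eqref{H}.

From now on $d\ge3$. We speak of the \emph{bulk case} if $\lambda_0\ne0$, and of the \emph{chiral case} if $\lambda_0=0$ and $\Gamma$ is bipartite. We always assume that one of the two holds. The first theorem provides the density.

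\begin{thm}\label{Tdens}
With probability one, the limit
\[
\rho(\lambda)=\lim_{\eta\downarrow0}\frac1\pi\int\frac{\eta\,N(d\mu)}{(\mu-\lambda)^2+\eta^2}
\]
exists and is finite for every $\lambda\ne0$, and also for $\lambda=0$ if $\Gamma$ is bipartite. In particular, $N(d\lambda)=\rho(\lambda)\,d\lambda$ away from the origin.
\end{thm}

Our main result is the following.

\begin{thm}\label{Tmain}
Let $V=V^*\in\cP$ be arbitrary. For every bounded interval $I$, each moment of $\xi_n(I)$ is bounded in $n$. Let $(N,\xi)$ be a limit in distribution of a subsequence of $(N_n,\xi_n)$. Almost surely on the event $\rho(\lambda_0)>0$, the conditional law of $\xi$ given $N$ is as follows.
\begin{itemize}
\item[(i)] In the bulk case, the points of $\xi$ multiplied by $\rho(\lambda_0)$ form the determinantal process with kernel \eqref{sine}.
\item[(ii)] In the chiral case, $\xi$ has no point at $0$, and its positive points multiplied by $\pi\rho(0)$ form the determinantal process with kernel \eqref{bessel}.
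\end{itemize}
\end{thm}

\begin{rema}
If $N_n$ has a nonrandom limit with $\rho(\lambda_0)>0$, then no subsequence or conditioning is needed, and by the moment bounds all correlation functions converge weakly. The scale $\pi\rho(0)$ in (ii) is the one predicted by the Banks--Casher relation \cite{BC}, and the condition $\rho(0)>0$ means that chiral symmetry is broken. The theorem concerns the theory without a fermion determinant. We do not treat the limit of large volume at fixed $n$.
\end{rema}

At strong coupling the positivity of the density can be verified, including at the origin.

\begin{thm}\label{Tstrong}
Let $|c_e|=c$ for all $e$, let $|\lambda_0|<2c\sqrt{d-1}$, and let $V=\beta V_0$. If $|\beta|$ is small enough, then $\rho(\lambda_0)>0$ with probability one.
\end{thm}

As in \cite{PS,Po}, we start from a quadratic equation for the resolvent. Here it is an infinite system that does not close, and we do not solve it. Instead we show that its solution near $\lambda_0$ is determined by the overlaps of the eigenvectors there. The main new step, Proposition~\ref{Ptwo}, shows that these overlaps are the same on all small scales.

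Several other ingredients are borrowed. The plan of proving universality through limiting loop equations is that of Bourgade and Huang \cite{BH}. The moment bound follows \cite{BMP}, and the net argument is in the spirit of \cite{RV}. Isolating an eigenspace by a resolvent, as in Proposition~\ref{Ptwo}, is a device from harmonic analysis on trees \cite{FS}. The limits are identified with the help of \cite{KM,Bu}.

\section{Proof of Basic Results}

Absorbing the phase of $c_e$ into $U_e$ changes only the coefficients of $V$, so we assume $c_e>0$. Constants $C$ may depend on the model, on $\lambda_0$, and on fixed paths, radii and test functions. They do not depend on $n$, nor on the trace $\tau$ and the scales $\eta,\nu$ introduced below.

We regard the elements of $\cP$ as functions of $n$ and $U$. The closure of $\cP$ in the norm $\sup_{n,U}\|f(U)\|$ is a separable $C^*$-algebra $\mathfrak A$, which contains $G(z)=(H-z)^{-1}$ for $z\notin\mathbb R$. By a \emph{trace} we mean a positive trace $\tau$ on $\mathfrak A$ with $\tau(P_x)=1$ for all $x$. Traces form a compact metrizable set, and $\tau_n=n^{-1}\Tr$ is a random element of it. Put
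\[
h=H-\lambda_0,\qquad A_\eta=\frac h{h^2+\eta^2},\qquad B_\eta=\frac\eta{h^2+\eta^2},
\]
\[
\sigma_\eta=\tau(B_\eta),\qquad \alpha_\eta(f)=\tau(fB_\eta)/\sigma_\eta .
\]
Then $G(\lambda_0\pm i\eta)=A_\eta\pm iB_\eta$, and $\alpha_\eta$ is a state with $\alpha_\eta(h^2)\le|X|\eta/\sigma_\eta$. In the chiral case let $X_\pm$ be the two classes of vertices and $P_\pm$ the corresponding projections. Since $HP_\pm=P_\mp H$ and $|X_+|=|X_-|$, every continuous $\phi$ satisfies
\begin{equation}\label{half}
\tau(P_\pm\phi(H))=\tfrac12\tau(\phi(H)).
\end{equation}

Let $\mathbb T$ be the universal covering tree of $\Gamma$, with a root $o$, chosen over $X_+$ in the chiral case. A vertex has parity $+$ or $-$ according as its distance from $o$ is even or odd. For $a,b\in\mathbb T$ let $u_{ab}=u_\gamma$, where $\gamma$ is the projection of the path from $a$ to $b$, and write $P_a=u_{aa}$. Then $u_{ab}u_{bc}=u_{ac}$.

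The \emph{kernel} of a linear functional $K$ on $\cP$ is $K(a,b)=K(u_{ba})$. When a trace is given, the kernel of $F\in\mathfrak A$ is $F(a,b)=\tau(Fu_{ba})$. Left multiplication by $h$ acts on kernels by
\[
(hK)(a,b)=\sum_{a'\sim a}c_{aa'}K(a',b)-\lambda_0K(a,b).
\]
For two kernels we define a function of quadruples $(a,x,y,b)$, with $x,y$ adjacent, by
\[
\{K,K'\}=c_{xy}\bigl(K(a,x)K'(y,b)-K(a,y)K'(x,b)\bigr).
\]
For a kernel or a function of quadruples, $|\cdot|_r$ is the maximal modulus over arguments within distance $r\ge1$ of $o$.

We now write down the Schwinger--Dyson equations. Fix a quadruple, and let $e$ be the edge under $xy$. If $F$ is a polynomial in resolvents and elements of $\cP$, then $T=u_{xa}Fu_{bx}$ is an $n\times n$ matrix in the block $P_x$. Let $v_T$ be the complex vector field with $v_TU_e=TU_e$ and $v_TU_e^*=-U_e^*T$, which does not move the other matrices. Then $v_Tf=\sum f'Tf''$, where $\partial f=\sum f'\otimes f''$ is given by the Leibniz rule and
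\[
\partial u_e=P_x\otimes u_e,\qquad \partial u_{\bar e}=-u_{\bar e}\otimes P_x,\qquad \partial G=-G(\partial H)G .
\]
Define a function of the quadruple by
\[
\Delta(F)=\sum\tau(T')\tau(T'')-\sum\tau(V'TV'').
\]
We call $\tau$ a \emph{solution} if $\Delta(F)=0$ for all $F$.

Denote by $\ell(F)$ the sum of the term containing $V$ and the terms in which $\partial$ falls on $u_{xa}$ or $u_{bx}$. It is a finite linear combination of values of the kernel of $F$. Its coefficients do not depend on $F$, and they are bounded and continuous in $\tau$ and in the coefficients of $V$. A term $F_1(\partial H)F_2$ of $\partial F$ contributes $\{F_1,F_2\}$. Therefore
\begin{align}
\Delta(B_\eta)&=\ell(B_\eta)-\{A_\eta,B_\eta\}-\{B_\eta,A_\eta\},\label{SDB}\\
\Delta(A_\eta)&=\ell(A_\eta)-\{A_\eta,A_\eta\}+\{B_\eta,B_\eta\},\label{SDA}
\end{align}
and for $f\in\cP$
\begin{multline}\label{SD2}
\Delta(A_\eta fB_\nu)=\{B_\eta,B_\eta fB_\nu\}-\{A_\eta fA_\nu,B_\nu\}-\{A_\eta,A_\eta fB_\nu\}\\
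-\{A_\eta fB_\nu,A_\nu\}+\ell(A_\eta fB_\nu)+\sum\tau(u_{xa}A_\eta f')\,\tau(f''B_\nu u_{bx}).
\end{multline}
The lemmas below are proved in the last section.

\begin{lem}\label{Libp}
Let $\tau=\tau_n$ and $\|f\|_2^2=\tau_n(f^*f)$. For every smooth function $\Phi(U)$,
\begin{gather}
\E\bigl[\Phi\,\Delta(F)+n^{-2}v_T\Phi\bigr]=0,\label{ibp}\\
\E|\Delta(F)|^2\le Cn^{-2}\,\E\Bigl(\|T\|_2+\sum\|T'\|_2\|T''\|_2\Bigr)^2,\label{var}
\end{gather}
where $C$ does not depend on $F$.
\end{lem}

A \emph{block} of a kernel is its $3\times3$ restriction to a vertex of $\mathbb T$ and two distinct neighbours of that vertex. Let $\cT_\eps$ be the closed set of traces such that, for all $\eta>0$, every block of $B_\eta$ is at least $(2\eps\sigma_\eta-|X|\eta)$ times the identity.

\begin{lem}\label{Lnd}
There is $\eps>0$ such that $\tau_n\in\cT_\eps$ with probability at least $1-e^{-n}$ for all large $n$. The same $\eps$ serves for all potentials $\beta V$ with $|\beta|\le1$. In the bulk case the same $\eps$ and the same event serve for all points of a neighbourhood of $\lambda_0$.
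\end{lem}

By these two lemmas, every limit in distribution of $\tau_n$ is almost surely a solution that belongs to $\cT_\eps$.

Call a state $\alpha$ \emph{nondegenerate} if all its blocks are at least $\eps$ and, in the bulk case, $|(h\alpha)(o,o)|\le\eps|\lambda_0|$. There is $C_0$ such that $\alpha_\eta$ is nondegenerate whenever $\tau\in\cT_\eps$ and $\sigma_\eta\ge C_0\eta$. For a nondegenerate state,
\begin{equation}\label{nonzero}
|\{\alpha,\alpha\}(x,x,y,y)|=c_{xy}\,|\alpha(x,x)\alpha(y,y)-\alpha(x,y)^2|\ge c_{xy}\eps^2 .
\end{equation}
Write $K_o=(hK)(o,o)$ in the bulk case and $K_o=K(o,o)$ in the chiral case.

\begin{lem}\label{Lrig}
Let $\alpha,\alpha'$ be nondegenerate states and let $K,K'$ be arbitrary kernels.
\begin{itemize}
\item[(a)] Put $\delta=|\{\alpha,K\}-\{K',\alpha'\}|_{r+1}$. There are numbers $\theta_\pm$ such that, for $a,b$ within distance $r$ of $o$ and $a$ of parity $\pm$,
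\[
|K(a,b)-\theta_\pm\alpha'(a,b)|+|K'(b,a)-\theta_\mp\alpha(b,a)|\le C\delta .
\]
\item[(b)] $|K|_r\le C\bigl(|\{\alpha,K\}+\{K,\alpha\}|_{r+1}+|K_o|\bigr)$.
\end{itemize}
\end{lem}

\begin{lem}\label{Lapr}
Let $\tau\in\cT_\eps$, $0<\eta\le1$ and $\delta_r=|\Delta(A_\eta)|_r+|\Delta(B_\eta)|_r$. For every $r$ there is $r'$ such that
\[
\sigma_\eta^2\le C(1+\delta_{r'}),\qquad\text{and}\qquad |A_\eta|_r\le C(1+\delta_{r'}/\sigma_\eta)\quad\text{if }\sigma_\eta\ge C_0\eta .
\]
\end{lem}

The next statement compares a scale $\eta$, which tends to zero last, with an arbitrary smaller scale $\nu$. Given a state $\varphi$, put
\[
\Theta f=\varphi(f)\quad\text{(bulk case)},\qquad
\Theta f=\sum_\pm2\varphi(fP_\pm)P_\pm\quad\text{(chiral case)} .
\]

\begin{prop}\label{Ptwo}
Let $\tau\in\cT_\eps$ be a solution, and let $\eta_j\to0$ be such that $\inf_j\sigma_{\eta_j}>0$ and $\alpha_{\eta_j}\to\varphi$. Let $\tau_k\to\tau$ in $\cT_\eps$ and $\nu_k\to0$. Assume that $\tau_k(\,\cdot\,B_{\nu_k})$ converges to a functional $\omega\neq0$ on $\mathfrak A$, and that $\tau_k(gA_{\nu_k})$ is bounded for each $g\in\cP$. Let $f\in\cP$ satisfy
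\begin{equation}\label{small}
\lim_{j\to\infty}\limsup_{k\to\infty}|\Delta(\eta_jA_{\eta_j}fB_{\nu_k})|_r=0\quad\text{for all }r,
\end{equation}
where $\Delta$ is computed with $\tau_k$. Then
\begin{equation}\label{two}
\lim_{\eta\to0}\omega(g\,\eta B_\eta f)=\omega(g\,\Theta f),\qquad g\in\cP .
\end{equation}
\end{prop}

\begin{proof}
Write $\eta,\nu$ for $\eta_j,\nu_k$, and compute all kernels with $\tau_k$. Here $o(1)$ is a quantity that vanishes when $k\to\infty$ and then $j\to\infty$. Put
\[
M=\eta A_\eta fB_\nu,\qquad K=\eta B_\eta fB_\nu,\qquad K'=\frac{\sigma_\nu}{\sigma_\eta}\,\eta A_\eta fA_\nu .
\]
Equation \eqref{SD2} becomes
\begin{multline*}
\sigma_\eta\bigl(\{\alpha_\eta,K\}-\{K',\alpha_\nu\}\bigr)=\Delta(M)+\{A_\eta,M\}+\{M,A_\nu\}-\ell(M)\\
-\eta\sum\tau_k(u_{xa}A_\eta f')\,\tau_k(f''B_\nu u_{bx}).
\end{multline*}
As $k\to\infty$, we have $M(a,b)\to\omega(u_{ba}\,\eta A_\eta f)$ and $K(a,b)\to\omega(u_{ba}\,\eta B_\eta f)$. Apply the spectral theorem in the GNS representation of $\omega$. As $\eta\to0$, the operator $\eta A_\eta$ tends strongly to $0$, and $\eta B_\eta$ tends strongly to the projection onto $\ker h$. Hence $M(a,b)=o(1)$, and the limit in \eqref{two} exists.

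The kernel of $A_\nu$ is bounded by assumption. As $k\to\infty$, the kernel of $A_\eta$ tends to its value for $\tau$, which is bounded uniformly in $j$ by Lemma~\ref{Lapr}. So the right-hand side above is $o(1)$. The states $\alpha_\eta$ and $\alpha_\nu$ are eventually nondegenerate. On any fixed ball, Lemma~\ref{Lrig}(a) gives
\begin{equation}\label{KK}
K(a,b)=\theta_\pm\alpha_\nu(a,b)+o(1),\qquad K'(a,a)=\theta_\mp\alpha_\eta(a,a)+o(1)
\end{equation}
for $a$ of parity $\pm$. The numbers $\theta_\pm$ are bounded, because $K$ is. To find them we use the identity $\eta A_\eta A_\nu=B_\eta(1-\nu B_\nu)$ and the fact that $\nu\sigma_\nu\to0$.

In the bulk case, $hK=\eta M$ and $(h\alpha_\nu)(o,o)=o(1)$. The first relation in \eqref{KK} then gives $\lambda_0(\theta_--\theta_+)\alpha_\nu(o,o)=o(1)$. Summing the second relation over one lift of each vertex of $\Gamma$, we get
\[
\theta_\pm=\tau_k(K')+o(1)=\omega(1)\varphi(f)+o(1).
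\]
In the chiral case we sum the second relation over lifts of $X_\mp$ only. By \eqref{half} and $A_\nu P_\mp=P_\pm A_\nu$,
\[
\tfrac12\theta_\pm=\tau_k(P_\mp K')+o(1)=\omega(1)\varphi(fP_\pm)+o(1).
\]
In both cases the first relation in \eqref{KK} is now \eqref{two} with $g=u_{ba}$.
\end{proof}

\begin{prop}\label{Pstab}
Let $\tau\in\cT_\eps$ be a solution with $\limsup_{\eta\to0}\sigma_\eta>0$. There are a number $\rho>0$, a nondegenerate state $\varphi$ and a linear functional $R$ on $\cP$ that satisfy
\begin{equation}\label{limeq}
\{R,\varphi\}+\{\varphi,R\}=\ell(\varphi),\qquad \{R,R\}-\pi^2\rho^2\{\varphi,\varphi\}=\ell(R)
\end{equation}
and have the following property. Let $\tau_k\to\tau$ in $\cT_\eps$, $\nu_k\to0$ and $\liminf\tau_k(B_{\nu_k})>0$. Assume that $\Delta(A_{\nu_k})$, $\Delta(B_{\nu_k})$ and $\Delta(A_\eta fB_{\nu_k})$, computed with $\tau_k$, tend to zero pointwise for all $f\in\cP$ and all rational $\eta>0$. Then
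\[
\tau_k(fA_{\nu_k})\to R(f),\qquad \tau_k(fB_{\nu_k})\to\pi\rho\,\varphi(f),\qquad f\in\cP .
\]
\end{prop}

\begin{proof}
Fix rational $\eta_j\to0$ such that $\inf\sigma_{\eta_j}>0$ and $\alpha_{\eta_j}$ converges. Call the limit $\varphi$; it is nondegenerate.

Take any sequence as in the statement. By Lemma~\ref{Lapr}, the functionals $\tau_k(\,\cdot\,A_{\nu_k})$ and $\tau_k(\,\cdot\,B_{\nu_k})$ are pointwise bounded. Let $(R,\omega)$ be a limit point. Since $\omega(h^2)=0$, we have $\omega(\eta B_\eta f)=\omega(f)$. Thus \eqref{two} with $g=1$, together with \eqref{half}, gives $\omega=\omega(1)\varphi$.

Put $\pi\rho=\omega(1)$. Then \eqref{SDB} and \eqref{SDA} give \eqref{limeq}. Moreover $R_o=1$ in the bulk case, because $hA_\nu=1-\nu B_\nu$, and $R_o=0$ in the chiral case, because $A_\nu P_\pm=P_\mp A_\nu$. By Lemma~\ref{Lrig}(b), the first equation in \eqref{limeq} determines $R$. By \eqref{nonzero}, the second then determines $\rho$. So all limit points of all such sequences coincide. One such sequence exists, namely $\tau_k=\tau$, $\nu_k=\eta_k$.
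\end{proof}

These two proofs use the potential only through the convergence of the coefficients of $\ell$. They therefore allow $\tau_k$ to come with a potential $\beta_kV$, if $\tau$ comes with the potential $(\lim\beta_k)V$.

\begin{proof}[Proof of Theorem~\ref{Tdens}]
Along a further subsequence, $\tau_n$ converges in distribution to some $\tau$, and $N$ is the spectral measure of $H$ under $\tau$. Cover $\mathbb R\setminus\{0\}$ by countably many neighbourhoods from Lemma~\ref{Lnd}. Then, almost surely, $\tau$ is a solution and for every admissible $\lambda_0$ it lies in some $\cT_\eps$.

If $\limsup\sigma_\eta=0$, then $\rho(\lambda_0)=0$. Otherwise, Proposition~\ref{Pstab} with $\tau_k=\tau$ shows that $\pi\rho$ is the only nonzero limit value of $\sigma_\eta$. Since $\sigma_\eta$ is continuous in $\eta$, it tends to $\pi\rho$. Thus $\rho(\lambda_0)=\rho$. Finally, the singular part of a measure is carried by the set where its Poisson integral tends to infinity.
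\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tstrong}]
Let $\tau$ be a solution for $V=0$. Let $\gamma$ be a nonempty cyclically reduced closed path with first edge $e$. The equation with $T=u_\gamma$ expresses $\tau(u_\gamma)$ as a signed sum of products of traces of shorter noncontractible closed paths. By induction, $\tau(u_\gamma)=0$. So the spectral measure of $H$ is $|X|$ times that of the weighted adjacency operator of $\mathbb T$. This is the Kesten--McKay law, and its density $\rho$ at $\lambda_0$ is positive.

Suppose the theorem fails. Then there are $\beta_k\to0$ and solutions $\tau_k\in\cT_\eps$ for $\beta_kV_0$ with $\lim_{\eta\to0}\tau_k(B_\eta)=0$. A subsequence converges to a solution $\tau$ for $V=0$. If $\eta_k\to0$ slowly enough, then $\tau_k(B_{\eta_k})\to\pi\rho$. Hence there are $\nu_k<\eta_k$ with $\tau_k(B_{\nu_k})=\pi\rho/2$. This contradicts Proposition~\ref{Pstab}.
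\end{proof}

For Theorem~\ref{Tmain} we need bounds down to the scale $1/n$, and a characterization of the two limiting processes.

\begin{lem}\label{Lmom}
Let $\tau=\tau_n$ and $1/n\le\nu\le1$. Then $\E\sigma_\nu^q\le C_q$ for every $q\ge1$, and
\begin{gather}
\E\bigl[|\Delta(A_\nu)|_r^2+|\Delta(B_\nu)|_r^2\bigr]\le C(n\nu)^{-2},\label{err1}\\
\E|\Delta(\eta A_\eta fB_\nu)|_r^2\le\frac C{(n\nu)^2}\,\E\bigl[\sigma_\nu\,\tau_n(f^*\eta^2A_\eta^2fB_\nu)\bigr]+\frac{C_\eta}{n^2\nu}.\label{err2}
\end{gather}
\end{lem}

Put $\phi_w(t)=(t-w)^{-1}$. Let $s$ be a Herglotz function, extended by $s(\bar w)=\overline{s(w)}$, whose measure is a point configuration $\xi=\sum\delta_{x_j}$, possibly with multiple points. Write $\xi(\psi)=\sum\psi(x_j)$, with the convention $\xi(\phi_w)=s(w)$.

A \emph{cylinder function} $\Phi$ is a smooth function of finitely many variables $\xi(\psi)$ that vanishes when $|s(i)|$ is large. Here each $\psi$ is $\Re\phi_w$, $\Im\phi_w$, or a real element of $C_c^\infty(\mathbb R)$. Let $\cV_\phi$ be the derivation on cylinder functions defined by
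\[
\cV_\phi\,\xi(\psi)=\xi(\hat\phi\psi'),\qquad
\hat\phi(t)=\begin{cases}\phi(t)&\text{in the bulk case,}\\ \phi(t)-\phi(-t)&\text{in the chiral case.}\end{cases}
\]

\begin{lem}\label{Lchar}
Let $\rho>0$, and let $s$ be a random function as above, with $\xi$ symmetric in the chiral case. Assume that $s(iL)\to i\pi\rho$ almost surely as the integer $L$ tends to infinity. Assume also that
\begin{equation}\label{loop}
\E\bigl[\cV_{\phi_w}\Phi-(s(w)^2+\pi^2\rho^2)\Phi\bigr]=0
\end{equation}
for all $w\notin\mathbb R$ and all cylinder functions $\Phi$. Then $\xi$ has the law described in Theorem~\ref{Tmain}, with $\rho(\lambda_0)=\rho$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Put $x_j=n(\lambda_j-\lambda_0)$, and let $f_{jk}$ be the matrix of $f$ in an eigenbasis of $H$. Define
\[
m_n(w)=\tau_n\bigl(G(\lambda_0+w/n)\bigr)=\xi_n(\phi_w),\qquad
\omega_n(f)=\tau_n(fB_{1/n})=\sum_j\frac{f_{jj}}{1+x_j^2}.
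\]
By Lemma~\ref{Lmom}, all moments of $\omega_n(1)$ are bounded. Hence so are those of $\xi_n(I)$.

\emph{Step 1: choice of a subsequence.} Let $F_\nu$ be one of $A_\nu$, $B_\nu$, $A_\eta u_\gamma B_\nu$, with $\eta$ rational. By \eqref{err1} and \eqref{err2}, the variables
\begin{equation}\label{tight}
\sum_{L=1}^nL^{1/2}|\Delta(F_{L/n})|_r^2,\qquad |\Delta(\eta A_\eta u_\gamma B_{1/n})|_r^2
\end{equation}
have expectations bounded in $n$. We pass to a subsequence and use Skorokhod's representation theorem. We may then assume that, almost surely, these countably many variables converge, and $\tau_n\to\tau$, $\xi_n\to\xi$, $\omega_n\to\omega$. We may also assume that $m_n(w)$ converges in the Riemann sphere for rational $w$. By the Borel--Cantelli lemma, $\tau_n\in\cT_\eps$ for large $n$.

By \eqref{err2} and the moment bounds, the limit of the second variable in \eqref{tight} has expectation at most $C\,\E[\omega(1)\,\omega(u_\gamma^*\eta^2A_\eta^2u_\gamma)]$. This tends to zero with $\eta$, by dominated convergence. So there is a nonrandom sequence $\eta_j\to0$ for which \eqref{small} holds almost surely for all $f\in\cP$, with the traces $\tau_n$ and the scales $1/n$.

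From now on we work on the event $\rho=\rho(\lambda_0)>0$. The functionals $\varphi$ and $R$ are those of Proposition~\ref{Pstab}. They are functions of $\tau$, and $\alpha_\eta\to\varphi$ as $\eta\to0$.

\emph{Step 2: the local law.} We claim that for $f\in\cP$ and integer $L$,
\begin{equation}\label{local}
\lim_{L\to\infty}\limsup_{n\to\infty}\bigl|\tau_n\bigl(fG(\lambda_0+iL/n)\bigr)-R(f)-i\pi\rho\varphi(f)\bigr|=0 .
\end{equation}
It suffices to prove convergence along any subsequence of $n$ with integers $L_n\to\infty$, $L_n=o(n)$. At such scales the errors $\Delta$ tend to zero, because the sums in \eqref{tight} are bounded. By Proposition~\ref{Pstab}, we need only show that $\tau_n(B_{L_n/n})\ge\pi\rho/2$ eventually.

Suppose this fails along a subsequence. Choose integers $L_n'\ge L_n$ with $L_n'/n\to0$ so slowly that $\tau_n(B_{L_n'/n})\to\pi\rho$. Let $L_n''$ be the largest integer in $[L_n,L_n']$ with $\tau_n(B_{L_n''/n})<\pi\rho/2$. Since $\eta B_\eta$ increases with $\eta$, we also have $\tau_n(B_{L_n''/n})\ge\pi\rho/4$. This contradicts Proposition~\ref{Pstab} at the scales $L_n''/n$.

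For fixed $w$ and $L$,
\begin{equation}\label{diff}
\bigl|\tau_n\bigl(fG(\lambda_0+w/n)\bigr)-\tau_n\bigl(fG(\lambda_0+iL/n)\bigr)\bigr|\le C_{w,L}\sum_j\frac{|f_{jj}|}{1+x_j^2}.
\end{equation}
Hence $\tau_n(fA_{1/n})$ is bounded, and $m_n-R(1)$ converges locally uniformly to a Herglotz function $s$ with measure $\xi$. By \eqref{local}, $s(iL)\to i\pi\rho$. In particular, $\omega(1)=\Im s(i)>0$.

\emph{Step 3: the eigenvectors.} Let $f\in\cP$ satisfy $\Theta f=0$. Then also $\Theta f^*=0$; in the chiral case this holds because $B_\eta$ commutes with $P_\pm$. Proposition~\ref{Ptwo} now applies at the scale $1/n$ and gives $\omega(f^*\eta B_\eta f)\to0$ as $\eta\to0$. For $\eta\ge1/n$ we have $\eta B_\eta\ge(1+n^2h^2)^{-1}$, so
\begin{equation}\label{que}
\sum_{j,k}\frac{|f_{kj}|^2}{(1+x_j^2)(1+x_k^2)}\to0 .
\end{equation}
Keeping only the diagonal terms of $\omega_n(f^*\eta B_\eta f)$, we also get
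\[
\sum_j\frac{|f_{jj}|^2}{1+x_j^2}\le\omega_n(f^*\eta B_\eta f)+\frac C{n\eta^2}.
\]
So the right-hand side of \eqref{diff} tends to zero, by the Schwarz inequality.

Now let $f\in\cP$ be arbitrary, and write $G=G(\lambda_0+w/n)$. By \eqref{half}, $\Theta(f-\Theta f)=0$ and $\tau_n((\Theta f)G)=\varphi(f)m_n(w)$. Applying \eqref{local} and \eqref{diff} to $f-\Theta f$, we obtain
\begin{equation}\label{Glim}
\tau_n(fG)\to R(f)+s(w)\varphi(f).
\end{equation}

\emph{Step 4: the limiting equation.} Fix adjacent vertices $x,y$ with $x$ even, and take the quadruple $(x,x,y,y)$. Then $T=P_xGu_{yx}$. The number $\kappa=\{\varphi,\varphi\}(x,x,y,y)$ is nonzero by \eqref{nonzero}. By \eqref{Glim} and \eqref{limeq},
\[
\Delta(G)=\ell(G)-\{G,G\}\to-\kappa\,(s(w)^2+\pi^2\rho^2).
\]
Let $\psi$ be one of the test functions allowed in a cylinder function, so that $|\psi'(t)|\le C/(1+t^2)$. Since $v_TH=c_{xy}(Tu_{xy}-u_{yx}T)$,
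\[
n^{-2}v_T\,\xi_n(\psi)=c_{xy}\bigl(Q(P_x,P_y)-Q(u_{yx},u_{yx})\bigr),\qquad
Q(f,g)=\sum_{j,k}\psi'(x_j)f_{jk}\,\phi_w(x_k)g_{kj}.
\]
By the Schwarz inequality, first in $k$ and then in $j$,
\[
|Q(f,g)|^2\le C\|f\|^2\omega_n(1)\sum_{j,k}\frac{|g_{kj}|^2}{(1+x_j^2)(1+x_k^2)},
\]
and the same holds with $(f,g)$ replaced by $(g,f^*)$ on the right. By \eqref{que}, we may therefore replace $f,g$ by $\Theta f,\Theta g$ with an error $o(1)$.

In the chiral case, $\Theta u_{yx}=0$, $\Theta P_x=2\varphi(P_x)P_+$ and $\Theta P_y=2\varphi(P_y)P_-$. Also $P_+\phi_w(nH)P_-=\frac12P_+\hat\phi_w(nH)$. Using \eqref{half}, we find in both cases
\[
n^{-2}v_T\,\xi_n(\psi)\to\kappa\,\xi(\hat\phi_w\psi').
\]

Let $\Phi$ be a cylinder function evaluated at $(m_n,\xi_n)$, and put $W_n=\Phi\Delta(G)+n^{-2}v_T\Phi$. We have just found the limit of $W_n$ on the event $\rho>0$. The sequence $W_n$ is bounded in $L^2$ on the whole probability space, by \eqref{var} and the bound $|Q|\le C\omega_n(1)$.

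If $\chi$ is a polynomial in the variables $\tau(u_\gamma)$, then $|v_T\chi(\tau_n)|\le Cn$. So \eqref{ibp} gives $\E[\chi(\tau_n)W_n]\to0$. By the $L^2$ bound, $\E[\chi(\tau)W_n]\to0$ for every bounded measurable $\chi$. We take $\chi$ supported on $\{\rho>0\}$. Since $\kappa$ and the shift $R(1)$ depend only on $\tau$, we conclude that \eqref{loop} holds for the conditional law given $\tau$. It holds first for a countable dense family of $w$ and $\Phi$, and then for all of them by dominated convergence.

Lemma~\ref{Lchar} identifies the conditional law of $\xi$ given $\tau$. This law depends only on $\rho(\lambda_0)$, which is a function of $N$. The theorem is proved.
\end{proof}

\section*{Auxiliary Results for Theorem~\ref{Tmain}}

\begin{proof}[Proof of Lemma~\ref{Libp}]
Let $D_Z$ be the derivative along $U_e\mapsto e^{tZ}U_e$, extended to all matrices $Z$ by complex linearity. These fields are divergence free for the Haar measure, and $v_T=\sum T_{ij}D_{E_{ij}}$. So the divergence of $v_T$ is
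\[
\sum_{i,j}\sum(T'E_{ij}T'')_{ij}=\sum\Tr T'\,\Tr T''.
\]
Its divergence with respect to \eqref{model} is therefore $n^2\Delta(F)$, which gives \eqref{ibp}.

For a real vector field $v$ on a closed manifold with weight $e^{-W}$, Bochner's identity for the weighted divergence reads
\[
\E(\operatorname{div}_Wv)^2=\E\bigl[\Tr\bigl((\nabla v)^2\bigr)+(\operatorname{Ric}+\operatorname{Hess}W)(v,v)\bigr].
\]
We apply it to the real and imaginary parts of $v_T$, in the variable $U_e$, with the Hilbert--Schmidt metric and $W=n\Tr V$. Here $\operatorname{Ric}+\operatorname{Hess}W\le Cn$, and $\nabla_Zv_T$ differs from $D_ZT$ by $\pm\frac12[Z,T]$. If $Z$ runs over an orthonormal basis of $\mathfrak u(n)$, then
\[
\sum_Z\|T'ZT''\|_{HS}^2=n^2\|T'\|_2^2\|T''\|_2^2,\qquad \sum_Z\|[Z,T]\|_{HS}^2\le4n^2\|T\|_2^2 .
\]
This proves \eqref{var}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lnd}]
For $\psi\in\mathbb C^X\otimes\mathbb C^n$ put $\psi_e=U_e\psi_{e_+}$, so that $(H\psi)_x=\sum_{e_-=x}c_e\psi_e$. Call vectors $\eps_1$-independent if every linear combination of them with a unit coefficient vector has norm at least $\eps_1$. We shall find $\eps_1>0$ such that, with probability at least $1-e^{-n}$, the following holds for all unit $\psi$ with $\|h\psi\|\le\eps_1$. Here $e\ne e'$ are edges leaving $x$.
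\begin{itemize}
\item In the bulk case, $\psi_x,\psi_e,\psi_{e'}$ are $\eps_1$-independent.
\item In the chiral case, if $\psi$ is supported on $X_\pm$, then $\|\psi_x\|\ge\eps_1$ for $x\in X_\pm$, and $\psi_e,\psi_{e'}$ are $\eps_1$-independent for $x\in X_\mp$.
\end{itemize}

This implies the lemma with $\eps=\eps_1^2/8$. Indeed, the values of the quadratic form of a block on unit vectors are $\tau_n(B_\eta S^*S)$, where $S=\zeta_0P_x+\zeta_1u_e+\zeta_2u_{e'}$ and $\|\zeta\|=1$. In the bulk case $h^2+S^*S\ge\eps_1^2/4$, even after $\lambda_0$ is moved by at most $\eps_1/2$. It remains to use $\tau_n(B_\eta h^2)\le|X|\eta$. In the chiral case $B_\eta$ commutes with $P_\pm$, so the cross terms between $\zeta_0P_x$ and $\zeta_1u_e+\zeta_2u_{e'}$ vanish. We then apply the same argument on the ranges of $P_+$ and $P_-$ separately, and use \eqref{half}.

\emph{Comparison with the Haar measure.} Fix $\psi$, and condition the Haar measure on the vectors $(\psi_e)_e$. This prescribes each $U_e$ on a subspace of almost surely constant dimension $k\le2$. The conditioned matrix can be written as $W_1(1_k\oplus W)W_2$. Here $W$ is Haar distributed in $U(n-k)$, and $W_1-1$, $W_2-1$ have rank at most $4$. A change of bounded rank alters $\Tr V$ by at most $C$. So the conditional expectation of $e^{-n\Tr V}$ varies by a factor at most $e^{Cn}$. Consequently, an event defined by $(\psi_e)_e$ has probability under \eqref{model} at most $e^{Cn}$ times its Haar probability. This is the only place where $V$ enters.

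\emph{Coincidences.} Fix $\psi$ and reveal the vectors $\psi_e$ in some order. Under the Haar measure, given the earlier ones, $\psi_e$ is uniform on a sphere in a complex affine space of dimension at least $n-1$. The radius is $\|\psi_{e_+}\|$ if $e$ precedes $\bar e$, and $\operatorname{dist}(\psi_{e_+},\mathbb C\psi_{\bar e})$ otherwise.

Let $0<\delta<t<1$. Call $e$ a \emph{coincidence} if this radius is at least $t^2/2$, and $\psi_e$ lies within $C\delta/t^2$ of the span of $\psi_{e_-}$ and the earlier vectors. This span has bounded dimension. So the conditional probability of a coincidence is at most $(C\delta/t^4)^{2n-C}$.

\emph{Choice of scales.} Let $p=4|X|+5$, let $t_0$ be small, and put $t_{j+1}=t_j^p$. Let $J$ exceed the total number of vertices and oriented edges, and put $\eps_1=t_J$. Suppose that $\psi$ violates the assertion. Let $\vartheta_e=\vartheta_{\bar e}$ be the sine of the angle between $\mathbb C\psi_e$ and $\mathbb C\psi_{e_-}$, or $0$ if one of these vectors vanishes. For some $j<J$, none of the numbers $\|\psi_x\|$, $\vartheta_e$ lies in $(\delta,t)=(t_{j+1},t_j)$.

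Let $Y=\{x:\|\psi_x\|\ge t\}$, which is not empty, and let $\partial Y$ be the set of its neighbours outside $Y$. Call an edge inside $Y$ \emph{good} if $\vartheta_e\ge t$, and \emph{bad} otherwise. Now set the components of $\psi$ outside $Y$ to zero, and round the others to a fixed $\delta$-net of the unit ball. The new vector, still denoted $\psi$, belongs to a set of cardinality $(C/\delta)^{2n|Y|}$. It satisfies $\|h\psi\|\le C\delta$, and inside $Y$ the numbers $\vartheta_e$ have changed by at most $C\delta/t$. We show that it has at least $|Y|+1$ coincidences for a suitable order.

\emph{Counting.} Let $Z$ be the set of vertices of $Y$ with no good edge. At each $x\in Y\setminus Z$, mark one good edge leaving $x$. At each $x\in\partial Y$, mark one edge leading to $Y$. Reveal first one orientation of each bad edge, then all other unmarked edges, and last the marked ones. Each bad edge gives a coincidence. So does each marked edge, by the equation $\|(h\psi)_x\|\le C\delta$ at its origin. If $b$ is the number of unoriented bad edges, we obtain
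\begin{equation}\label{count}
|Y|+b-|Z|+|\partial Y|
\end{equation}
coincidences.

Consider the bulk case. Since $\lambda_0\ne0$, every vertex of $Y$ has an edge inside $Y$. There are three possibilities.

1. Let $Y\ne X$. The connected components of the graph formed by the bad edges cover $Z$. Each contributes at least $0$ to $b-|Z|$, unless it is a tree contained in $Z$, which contributes $-1$. Such a tree has $m\ge2$ vertices, and it sends $dm-2(m-1)>d$ edges to $\partial Y$. As $\partial Y\neq\emptyset$, there are fewer than $|\partial Y|$ such trees. Thus \eqref{count} exceeds $|Y|$.

2. Let $Y=X$ and $b\ge1$. Then $b\ge\max(1,d|Z|/2)>|Z|$, and \eqref{count} again exceeds $|Y|$.

3. Let $Y=X$ and $b=0$. Then \eqref{count} equals $|Y|$, and some unit combination of $\psi_x,\psi_e,\psi_{e'}$ has norm at most $C\delta$. The edge $e$ is good, so $\psi_{e'}$ lies within $C\delta/t^2$ of the span of $\psi_x$ and $\psi_e$. Since $d\ge3$, we may mark a third edge at $x$ and reveal $e$ before $e'$. Then $e'$ is one more coincidence.

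Consider the chiral case, with $Y\subset X_+$, say. Here \eqref{count} equals $|\partial Y|$. Since $\Gamma$ is regular and connected, $|\partial Y|\ge|Y|$, with equality only for $Y=X_+$. In that case the assertion fails for a pair $\psi_e,\psi_{e'}$ at a vertex of $X_-$. This gives one more coincidence, as in case 3.

Finally, we sum over $j$, the set $Y$, the order, the set of coincidences and the net. Since $\delta=t^p$, the probability that a violating $\psi$ exists is at most a sum of boundedly many terms
\[
e^{Cn}(C/\delta)^{2n|Y|}(C\delta/t^4)^{(2n-C)(|Y|+1)}\le C^nt_0^{2n-C}.
\]
The constants do not depend on $t_0$. Taking $t_0$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lrig}]
(a) Restrict the kernels to the ball of radius $r+1$. Write $K_x$ for a row and $K^x$ for a column. For adjacent $x,y$,
\begin{equation}\label{tensor}
\alpha^x\otimes K_y-\alpha^y\otimes K_x=(K')^x\otimes\alpha'_y-(K')^y\otimes\alpha'_x+O(\delta).
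\end{equation}
Let $x$ be within distance $r$ of $o$. By nondegeneracy, there is a functional of norm at most $C$ that vanishes on $\alpha^x$ and equals $1$ on $\alpha^y$. Applying it to the first factor, we see that $K_x$ is within $C\delta$ of the span of $\alpha'_x$ and $\alpha'_y$. This holds for two different neighbours $y_1,y_2$, and the rows $\alpha'_x,\alpha'_{y_1},\alpha'_{y_2}$ are $\eps$-independent. Hence $K_x=\theta_x\alpha'_x+O(\delta)$ for some number $\theta_x$. In the same way, $(K')^x=\theta'_x\alpha^x+O(\delta)$.

Substituting into \eqref{tensor}, we get $\theta_y=\theta'_x+O(\delta)$ for all adjacent $x,y$ in the ball of radius $r$. So (a) holds with $\theta_+=\theta_o$ and $\theta_-=\theta'_o$.

(b) Apply (a) with $\alpha'=\alpha$ and $K'=-K$. The entry $(o,o)$ gives $\theta_-=-\theta_++O(\delta)$. In the chiral case, $K_o=\theta_+\alpha(o,o)+O(\delta)$. In the bulk case,
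\[
K_o=-\theta_+\bigl(2\lambda_0\alpha(o,o)+(h\alpha)(o,o)\bigr)+O(\delta).
\]
In both cases the coefficient of $\theta_+$ is bounded away from zero. So $|\theta_\pm|\le C(\delta+|K_o|)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lapr}]
Let $\sigma_\eta\ge C_0\eta$. Dividing \eqref{SDB} by $\sigma_\eta$, we get
\[
|\{\alpha_\eta,A_\eta\}+\{A_\eta,\alpha_\eta\}|_{r+1}\le C+\delta_{r+1}/\sigma_\eta .
\]
Since $|(A_\eta)_o|\le1$, Lemma~\ref{Lrig}(b) gives the second bound. For the first bound we may assume $\sigma_\eta\ge\max(C_0,1)$. Then \eqref{SDA}, \eqref{nonzero} and the second bound give
\[
\sigma_\eta^2\le C\bigl(1+\delta_{r'}+\delta_{r'}^2/\sigma_\eta^2\bigr),
\]
which implies $\sigma_\eta^2\le C(1+\delta_{r'})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lmom}]
Let $G=G(\lambda_0\pm i\nu)$, so that $\|G\|_2^2=\sigma_\nu/\nu\ge1/C$. Let $\delta_r$ be as in Lemma~\ref{Lapr}, at the scale $\nu$. All quantities below are bounded by powers of $n$, so the event $\tau_n\notin\cT_\eps$ is negligible. By \eqref{var} and Lemma~\ref{Lapr},
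\[
\E\delta_r^2\le C(n\nu)^{-2}\E\sigma_\nu^2,\qquad \E\sigma_\nu^4\le C(1+\E\delta_{r'}^2)\le C(1+\E\sigma_\nu^2).
\]
Hence $\E\sigma_\nu^4\le C$, and \eqref{err1} follows.

Next apply \eqref{var} to $F=\eta A_\eta fB_\nu$. When $\partial$ falls on $B_\nu$,
\[
\|T'\|_2^2\|T''\|_2^2\le C\|\eta A_\eta fG\|_2^2\,\|G\|_2^2=C\nu^{-2}\sigma_\nu\,\tau_n(f^*\eta^2A_\eta^2fB_\nu).
\]
The squares of all other terms are at most $C_\eta\sigma_\nu/\nu$. This proves \eqref{err2}.

For the higher moments, let $\Delta=\Delta(G)=\ell(G)-\{G,G\}$, with the corresponding $T$. The field $v_T$ turns $G(a,b)$, $\tau_n(u_\gamma)$ and their conjugates into traces with at most three resolvents. These are bounded by $C\sigma_\nu/\nu^2$. Therefore, on $\cT_\eps$,
\[
n^{-2}\bigl(|v_T\Delta|+|v_T\bar\Delta|\bigr)\le C\sigma_\nu(1+|G|_{r'})\le C(1+\delta_{r''})
\]
for suitable radii $r',r''$. In the last step we used Lemma~\ref{Lapr} if $\sigma_\nu\ge C_0\nu$, and $\|G\|\le1/\nu$ otherwise. Now \eqref{ibp} with $\Phi=\bar\Delta|\Delta|^{2q-2}$ and H\"older's inequality give
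\[
\E\delta_r^{2q}\le C_q\bigl(1+\E\delta_{r''}^q\bigr).
\]
By induction over $q=2,4,8,\dots$, all moments of every $\delta_r$ are bounded. By Lemma~\ref{Lapr}, so are those of $\sigma_\nu$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lchar}]
\emph{Behaviour at infinity.} The functions $w\mapsto s(Lw)$, $L>0$, form a normal family. Every limit as $L\to\infty$ equals $i\pi\rho$ on the positive imaginary axis, and hence on the upper half-plane. It follows that $s$ has no linear term and that
\begin{equation}\label{growth}
\xi([0,L])/L\to\rho,\qquad \xi([-L,0])/L\to\rho .
\end{equation}
The Herglotz representation gives
\[
\Re s(iL)-\Re s(i)+\sum_{|x_j|<L}\frac{x_j}{1+x_j^2}=\frac1L\sum_jg(x_j/L)+o(1),\qquad g(t)=\frac t{1+t^2}-\frac{\mathbf 1_{|t|\ge1}}t .
\]
The function $g$ is odd and is $O(|t|^{-3})$, so the right-hand side tends to zero by \eqref{growth}. Therefore
\begin{equation}\label{pv}
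s(w)=\lim_{L\to\infty}\sum_{|x_j|<L}\frac1{x_j-w}.
\end{equation}

\emph{Conditional laws.} Take $L$ such that almost surely $\pm L$ are not points of $\xi$; this excludes only countably many $L$. Put $s_L(w)=s(w)-\sum_{|x_j|<L}\phi_w(x_j)$. For $\phi\in C_c^\infty(-L,L)$ we use the Helffer--Sj\"ostrand formula $\phi=\pi^{-1}\int\phi_w\,\bar\partial\tilde\phi(w)\,d^2w$. Here $\tilde\phi$ is an almost analytic extension with compact support in $|\Re w|<L$, and $\bar\partial\tilde\phi=O(|\Im w|^3)$. Integrating \eqref{loop} against $\pi^{-1}\bar\partial\tilde\phi$, we obtain
\begin{equation}\label{bbgky}
\E\Bigl[\cV_\phi\Phi+\Phi\Bigl(\sum_{|x_j|,|x_k|<L}\frac{\phi(x_j)-\phi(x_k)}{x_j-x_k}-2\sum_j\phi(x_j)s_L(x_j)\Bigr)\Bigr]=0 .
\end{equation}
The quotient means $\phi'(x_j)$ when $x_j=x_k$. Fubini's theorem applies because $|s(w)|\le C/|\Im w|$ on the supports of $\Phi$ and $\tilde\phi$.

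Take $\phi(t)=\delta\phi_0(t/\delta)$, with $\phi_0\in C_c^\infty$ odd and $\phi_0'(0)=1$, and let $\delta\to0$. We get $\E[\Phi\,\xi(\{0\})^2]=0$. So $\xi$ has no point at $0$.

Let $I=(-L,L)$ in the bulk case and $I=(0,L)$ in the chiral case, and let $\phi\in C_c^\infty(I)$. Choose $\chi\in C_c^\infty(-L,L)$ with $0\le\chi\le1$ and $\chi=1$ near the support of $\hat\phi$. The derivation $\cV_\phi$ annihilates $\xi(\chi)$ and $s(w)-\xi(\chi\phi_w)$. In \eqref{bbgky} take $\Phi=\Phi_1\Phi_2$. Here $\Phi_2$ is a compactly supported smooth function of finitely many of these variables, including $\xi(\chi)$ and the one with $w=i$. The factor $\Phi_1$ is a polynomial in variables $\xi(\psi)$ with $\psi\in C_c^\infty(I)$.

Now let $\chi$ increase to the indicator of $(-L,L)$. We find that, conditionally on $s_L$ and on the number $l$ of points in $I$, the symmetric law $\mu$ of these points satisfies
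\begin{equation}\label{div}
\int\Bigl(\sum_j\partial_jv_j+\sum_{j\ne k}\frac{v_j-v_k}{x_j-x_k}+\sum_jv_j\,\partial_j\log W\Bigr)d\mu=0
\end{equation}
for $v_j=\Phi_1\phi(x_j)$. By \eqref{pv}, in the bulk case
\[
W=\prod_{j=1}^lw_L(x_j),\qquad w_L(t)=\prod_{x\in\xi,\ |x|>L}(1-t/x)^2,
\]
where the infinite product is a principal value. In the chiral case the mirror images of the points add the factor $\prod_{j,k=1}^l(x_j+x_k)$ to $W$.

The linear span of the fields $\Phi_1\phi(x_j)$ contains the fields $\phi(x_j)\prod_{k\ne j}\psi(x_k)$, since the product is a polynomial in $\psi(x_j)$ and the sums $\xi(\psi^m)$. By polarization and approximation by tensor products, \eqref{div} extends to all smooth fields with compact support in $I^l$ that commute with permutations.

Take $v_j=\chi_1(x)\sum_k\delta\phi_0((x_j-x_k)/\delta)$, where $\chi_1\ge0$ is a symmetric cutoff, and let $\delta\to0$. The integrand in \eqref{div} stays bounded. Its limit is zero at configurations of distinct points, and positive at all other configurations with $\chi_1>0$. So there are no multiple points. On the connected set $x_1<\dots<x_l$, equation \eqref{div} says that $\mu$ divided by
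\begin{equation}\label{dlr}
W\prod_{j<k}(x_j-x_k)^2
\end{equation}
has zero gradient as a distribution. Hence $\mu$ has density proportional to \eqref{dlr}.

\emph{The bulk case.} We use the following theorem of Kuijlaars and Mi\~na-D\'iaz \cite[Theorem 1.3]{KM}. Let $\dots<p_{-1}<0\le p_0<\dots$ satisfy $p_k/k\to1$ as $k\to\pm\infty$, and let $\sum_{0<|p_k|<S}1/p_k$ converge as $S\to\infty$. Consider the orthogonal polynomial ensemble on $[-L,L]$ with weight $\prod_{|p_k|>L}(1-t/p_k)^2$ and with $\#\{k:|p_k|\le L\}$ points. Then its correlation kernel tends to \eqref{sine} locally uniformly as $L\to\infty$.

By \eqref{growth} and \eqref{pv}, this applies almost surely to the points $\rho x_j$. So their conditional Laplace functionals converge to that of the sine process. Taking expectations proves (i).

\emph{The chiral case.} Number the positive points in increasing order and put $t_k=(\pi\rho x_k)^2$. By \eqref{growth}, $t_k/k^2\to\pi^2$. Rewrite \eqref{dlr} in these variables, and let the endpoint of the interval increase to $t_{l+1}$. We see that, given $(t_k)_{k>l}$, the points $0<t_1<\dots<t_l$ have density proportional to
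\begin{equation}\label{hard}
\prod_{j<k\le l}(t_j-t_k)^2\prod_{j\le l}\prod_{k>l}(1-t_j/t_k)_+^2 .
\end{equation}
Let $(t'_k)$ be the squares of the points of an independent process with kernel \eqref{bessel}. This is the Bessel process of index $0$. It also satisfies $t'_k/k^2\to\pi^2$ almost surely, and it has the conditional laws \eqref{hard} by Bufetov's theorem \cite{Bu}. See also \cite{MS}, where an analogue of \cite{KM} is proved. We finish by a direct comparison.

Fix $\theta>1$. The sequence $\theta t'$ has the conditional laws \eqref{hard} as well. With probability tending to one as $l\to\infty$, we have $t_k\le\theta t'_k$ for all $k>l$. On this event, the conditional density for $t$ is the conditional density for $\theta t'$ times a function that decreases in each coordinate.

The density \eqref{hard} on ordered configurations is log-supermodular. By the FKG inequality \cite{KR}, increasing functions are positively correlated under it. Hence $\E F(t)\le\E F(\theta t')$ for every bounded, continuous, increasing function $F$ of finitely many coordinates. Let $\theta\to1$, and then exchange the roles of $t$ and $t'$. We conclude that $t$ and $t'$ have the same law, which proves (ii).
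\end{proof}

\end{document}
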